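\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\K{\mathcal{K}}
\def\B{\mathcal{B}}
\def\Mod{\mathrm{Mod}}
\def\Sp{\mathrm{Sp}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\FP{\mathrm{FP}}
\def\Hom{\mathrm{Hom}}
\def\Tor{\mathrm{Tor}}
\def\Nov{\widehat{\Lambda}_{\chi}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Stable finiteness for the Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\scriptsize
\tableofcontents
}

\section{Introduction}

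Let $\Sigma$ be a compact connected oriented surface of genus $g \ge 3$ with at most one boundary component. Let $\Mod$ be its mapping class group, and let $\I \subset \Mod$ be the Torelli group, which consists of the classes acting trivially on $H_1(\Sigma,\Z)$. For any group $\Gamma$, put $\gamma_1\Gamma = \Gamma$ and $\gamma_{s+1}\Gamma = [\Gamma,\gamma_s\Gamma]$. The $s$th term $\J(s)$ of the \emph{Johnson filtration} is the kernel of the action of $\Mod$ on $\pi_1(\Sigma)/\gamma_{s+1}\pi_1(\Sigma)$ (the outer action, if $\Sigma$ is closed). Thus $\J(1) = \I$, the group $\K = \J(2)$ is the \emph{Johnson kernel}, and $\gamma_s\I \subset \J(s)$ for all $s$.

All of these groups have infinite index in $\Mod$, and it is a long-standing problem to decide which of their homology groups are finitely generated (see the problem lists~\cite{Farb,Margalit}). For $\I$ itself, Gaifullin~\cite{GaiTorelli} recently proved finite generation in degrees $k \le g-2$. Below $\I$, the positive results known to us all concern degree one. We treat every degree and every term of the filtration.

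\begin{theorem} \label{theorem:main}
Let $k \ge 1$ and $g \ge 2k+2$. If a subgroup $G \subset \I$ contains $\gamma_s\I$ for some $s$, then $H_k(G,\Z)$ is a finitely generated abelian group. In particular, $H_k(\J(s),\Z)$ is finitely generated for every $s \ge 1$.
\end{theorem}

\begin{remark}
The bound on $g$ does not depend on $s$. In degree one, Dimca and Papadima~\cite{DP} proved that $H_1(\K,\Q)$ is finite dimensional for closed surfaces of genus $g \ge 4$. After work of Ershov and He~\cite{EH}, Church, Ershov and Putman~\cite{CEP} showed that the group $\K$ is finitely generated for $g \ge 4$, and that $\J(s)$ and $\gamma_s\I$ are finitely generated for $s \ge 3$ and $g \ge 2s-1$.
\end{remark}

\begin{example} \label{example:kernel}
The group $H_2(\K,\Z)$ is finitely generated for $g \ge 6$. As far as we know, this is new even with rational coefficients. The range in Theorem~\ref{theorem:main} cannot be made better than linear: if $\Sigma$ is closed, then $\K$ has cohomological dimension $2g-3$~\cite{BBM}, and $H_{2g-3}(\K,\Z)$ has infinite rank~\cite{GaiTop}.
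\end{example}

Our second theorem says that, in the same range, homology does not grow in nilpotent covers of bounded class.

\begin{theorem} \label{theorem:covers}
Let $k \ge 1$ and $g \ge 2k+2$.
\begin{enumerate}
\item For each $s$, the number of generators of $H_k(G,\Z)$ is bounded as $G$ runs over all groups with $\gamma_s\I \subset G \subset \I$.
\item There are only finitely many characters $\rho: \I \rightarrow \C^{\times}$ with $H_k(\I,\C_{\rho}) \ne 0$, and they all have finite order.
\end{enumerate}
\end{theorem}

We follow the strategy by which Calegari and Emerton~\cite{CE} proved that the completed homology of $\SL_n(\Z)$ is finitely generated over $\Z_p$ in the stable range. They regard homology at infinite level as a finitely generated module over a Noetherian ring, the Iwasawa algebra. A spectral sequence from homological stability shows that this module is \emph{small}. The module also carries an action of the larger group $\GL_n(\Q_p)$, and they show that with so much symmetry it cannot be small without being finite. Homology at finite level is then recovered by the Hochschild--Serre spectral sequence. For us, the Noetherian ring is $\Lambda = \Z[\I/\gamma_s\I]$, the extra symmetry comes from $\Sp_{2g}(\Z)$, and the size of a module is measured by its Bieri--Strebel invariant.

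\subsection{Attributions}
Besides~\cite{CE}, we borrow several ideas. Section~\ref{section:lambda} adapts to modules over $\Lambda$ the method of Gaifullin~\cite{GaiTorelli}, who combined the complex of homologous curves with the bounded generation of $\Sp_{2g}(\Z)$. The use of symplectic symmetry to constrain the support of a module is due, for $H_1(\K,\C)$, to Dimca and Papadima~\cite{DP}. Commuting mapping classes were used to control the Bieri--Neumann--Strebel invariant in~\cite{EH,CEP}. Lemmas~\ref{lemma:tor} and~\ref{lemma:sigma} belong to the theory of Bieri, Neumann, Strebel and Sikorav~\cite{BS,BNS,Sikorav}, and we prove the special cases that we need.

\section{Torelli Groups}

Put $H = H_1(\Sigma,\Z)$, let $\omega \in \wedge^2 H$ be the symplectic element, and write $\Sp = \Mod/\I \simeq \Sp_{2g}(\Z)$. The Dehn twist $T_a$ about a curve $a$ of class $x$ acts on $H$ by the transvection $t_x$. We refer to~\cite{FM} for general facts about mapping class groups.

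\subsection{Bounding pairs}
By theorems of Johnson~\cite{JohnsonI,JohnsonIII}, the group $\I$ is finitely generated, and the $\Sp$-module $V := H_1(\I,\R)$ is given by
$$V \simeq \wedge^3 H_{\R} \quad \text{if } \partial\Sigma \ne \emptyset, \qquad\qquad V \simeq \wedge^3 H_{\R}/(\omega \wedge H_{\R}) \quad \text{if } \partial\Sigma = \emptyset.$$
Suppose that two disjoint non-separating curves $a$ and $a'$ together form the boundary of a subsurface $R$ of genus $h$. Then the bounding pair map $b = T_a T_{a'}^{-1}$ lies in $\I$. Its class in $V$ is $\pm [a] \wedge \omega_R$, where $\omega_R$ is the symplectic element of a maximal symplectic summand of $H_1(R,\Z)$~\cite{JohnsonAb}. We call $b$ \emph{essential} if $1 \le h \le g-2$. The set $\B$ of essential bounding pair maps is countable, and it is stable under conjugation by $\Mod$.

\begin{lemma} \label{lemma:span}
The $\Sp$-orbit of the class of any $b \in \B$ spans $V$.
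\end{lemma}

\begin{proof}
Since $\Sp$ is Zariski dense in $\Sp_{2g}(\R)$, the module $\wedge^3 H_{\R}$ is the sum of two non-isomorphic irreducible modules. These are $\omega \wedge H_{\R}$ and the kernel of the contraction $\wedge^3 H_{\R} \rightarrow H_{\R}$. It is enough to check that $[a] \wedge \omega_R$ lies in neither. Its contraction is a non-zero multiple of $[a]$, so it does not lie in the second. If it were equal to $y \wedge \omega$, then contracting would show that $y$ is a non-zero multiple of $[a]$. The images of $\omega_R$ and $\omega$ in $\wedge^2(H_{\R}/\R[a])$ would then be proportional. But their ranks are $2h$ and $2g-2$.
\end{proof}

\subsection{Complexes of curves}
Let $x \in H$ be primitive. The \emph{complex of homologous curves} $X_x$ has as vertices the isotopy classes of oriented simple closed curves of class $x$. Vertices span a simplex if they have disjoint representatives.

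\begin{prop} \label{prop:minahan}
The reduced integral homology of $X_x$ vanishes in degrees $\le g-3$.
\end{prop}

\begin{proof}
For closed $\Sigma$, this is the main theorem of Minahan~\cite{Minahan}. If $\Sigma$ has boundary, then capping it with a disc gives a simplicial map from the curve complex of $\Sigma$ to that of the closed surface. The fibres of this map are trees~\cite[\S7]{KLS}, and $X_x$ is the full preimage of the corresponding complex for the closed surface. So the two complexes are homotopy equivalent.
\end{proof}

An element of $\I$ that preserves a simplex of $X_x$ fixes each of its vertices. Indeed, the curves of a simplex with at least two vertices cut $\Sigma$ into pieces arranged in an oriented circle, and the element rotates this circle. If $\Sigma$ has boundary, the piece containing it is preserved. If not, each piece contains two curves with algebraic intersection number one, and so cannot be moved off itself by an element of $\I$.

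Next, let $S$ be a compact connected oriented surface, and fix an open interval in $\partial S$. A \emph{tethered torus} is a subsurface of genus one with one boundary circle, together with an embedded arc in its complement joining that circle to the interval. Let $Y(S)$ be the complex whose $p$-simplices are the isotopy classes of systems of $p+1$ disjoint tethered tori. The following is due to Hatcher and Vogtmann~\cite{HV}; see also~\cite{Putman}.

\begin{prop} \label{prop:tether}
If $S$ has genus $h$, then $Y(S)$ is $(h-3)/2$-connected.
\end{prop}

We use these complexes in the usual way~\cite[Ch.~VII]{Brown}. Suppose that a group $\Gamma$ acts on a simplicial complex $Y$ whose reduced integral homology vanishes in degrees $<k$, and let $L$ be a $\Gamma$-module. There is a spectral sequence
\begin{equation} \label{eq:ss}
E^1_{p,q} = H_q(\Gamma, C_p(Y) \otimes L) = \bigoplus_{\sigma} H_q(\Gamma_{\sigma},L_{\sigma}),
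\end{equation}
whose abutment surjects onto $H_j(\Gamma,L)$ for each $j \le k$. The sum is over orbits of $p$-simplices, and $L_{\sigma}$ is the twist of $L$ by the orientation character of the stabilizer $\Gamma_{\sigma}$. If $\Gamma$ is normal in a larger group that acts on both $Y$ and $L$, then the larger group acts on the spectral sequence.

Recall also that a central element $z \in \Gamma$ acts trivially on $H_*(\Gamma,L)$. Hence $H_*(\Gamma,L) = 0$ whenever $z-1$ is bijective on $L$.

\subsection{Homology of nilpotent covers}
Fix $s \ge 2$, and put
$$N = \I/\gamma_s\I, \qquad Q = \Mod/\gamma_s\I, \qquad \Lambda = \Z[N], \qquad M_k = H_k(\gamma_s\I,\Z).$$
The group $N$ is finitely generated and nilpotent, $Q/N = \Sp$, and $\Hom(N,\R)$ is the dual space $V^*$. The integral group ring of a polycyclic group is Noetherian~\cite{Hall}; this applies to $\Lambda$. The $\Lambda$-module $M_k$ is our analogue of completed homology. The action of $N$ on it extends to $Q$.

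\begin{lemma} \label{lemma:Q}
If $M_q$ is finitely generated over $\Z$ for all $q<k$, then $M_k$ is finitely generated over $\Z[Q]$.
\end{lemma}

\begin{proof}
The groups $\Mod$ and $\Sp$ are of type $\FP_{\infty}$~\cite{Harer,BorelSerre}, and therefore so is $Q$. It follows that a $\Z[Q]$-module that is finitely generated over $\Z$ is of type $\FP_{\infty}$. (For a torsion-free module, tensor it with a resolution of $\Z$. For a finite module, pass to a subgroup of finite index that acts trivially.)

A finite type free resolution of $\Z$ over $\Z[\Mod]$ gives a complex $C_*$ of finitely generated free $\Z[Q]$-modules with homology $M_*$. Its cycles and boundaries fit into exact sequences
$$0 \rightarrow B_q \rightarrow Z_q \rightarrow M_q \rightarrow 0, \qquad 0 \rightarrow Z_{q+1} \rightarrow C_{q+1} \rightarrow B_q \rightarrow 0.$$
Starting from $Z_0 = C_0$, we find inductively that $Z_q$ is of type $\FP_{\infty}$ for $q \le k$. In particular $Z_k$ is finitely generated, and hence so is $M_k$.
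\end{proof}

\section{Finite generation over \texorpdfstring{$\Lambda$}{Lambda}} \label{section:lambda}

For completed homology, finite generation over the Iwasawa algebra follows from Nakayama's lemma. In our setting the corresponding statement needs a geometric argument.

\begin{prop} \label{prop:lambda}
Let $k \le g-2$. If $M_q$ is finitely generated over $\Z$ for all $q<k$, then $M_k$ is finitely generated over $\Lambda$.
\end{prop}

For primitive $x \in H$, let $P_x \subset Q$ be the preimage of the cyclic group $\langle t_x \rangle \subset \Sp$. Call a $\Z[P_x]$-module \emph{locally finite} if each of its finitely generated submodules is finitely generated over $\Lambda$. Since $P_x$ is polycyclic, both $\Lambda$ and $\Z[P_x]$ are Noetherian. Hence sums, submodules, quotients and extensions of locally finite modules are locally finite.

\begin{lemma} \label{lemma:twist}
If $k \le g-2$, then $M_k$ is a locally finite $\Z[P_x]$-module for every primitive $x$.
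\end{lemma}

\begin{proof}
Put $\Gamma = \gamma_s\I$, and consider~\eqref{eq:ss} for the action of $\Gamma$ on $X_x$, with $L = \Z$. The preimage of $P_x$ in $\Mod$ fixes $x$ and so acts on $X_x$. Thus we have a spectral sequence of $\Z[P_x]$-modules. By Proposition~\ref{prop:minahan}, it suffices to prove that each $E^1_{p,q}$ is locally finite.

The group $E^1_{p,q}$ is spanned by the images of the groups $H_q(\Gamma_{\sigma},\Z)$, where $\sigma$ runs over the $p$-simplices. Let $y$ lie in one of these images, and let $a$ be a vertex of $\sigma$. The twist $T_a$ fixes every vertex of $\sigma$. It commutes with $\Gamma_{\sigma}$, because $\Gamma_{\sigma}$ fixes $a$. Hence $T_a y = y$. Now $T_a$ maps to $t_x$, so every element of $P_x$ is the product of an element of $N$ and a power of $T_a$. Therefore $\Z[P_x]y = \Lambda y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lambda}]
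A theorem of Tavgen'~\cite{Tavgen} states that, for $g \ge 2$, the group $\Sp_{2g}(\Z)$ is a product of finitely many root subgroups. Each long root subgroup has the form $\langle t_u \rangle$. Each short root subgroup consists of the elements $t_{u+v}^{n} t_u^{-n} t_v^{-n}$, where $u$ and $v$ are two orthogonal members of a symplectic basis. So there are primitive vectors $x_1,\ldots,x_r$ with
$$Q = P_{x_r} \cdots P_{x_2} P_{x_1}.$$
By Lemma~\ref{lemma:Q}, there is a finitely generated $\Lambda$-submodule $F_0 \subset M_k$ with $\Z[Q]F_0 = M_k$. Put $F_i = \Z[P_{x_i}]F_{i-1}$. By Lemma~\ref{lemma:twist} and induction, each $F_i$ is finitely generated over $\Lambda$. Finally, $F_r = M_k$.
\end{proof}

\section{Generic Vanishing}

Call an $\I$-module $L$ \emph{generic} if $b-1$ is bijective on $L$ for every $b \in \B$. The next result is what makes $M_k$ small.

\begin{prop} \label{prop:vanish}
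Let $k \ge 1$ and $g \ge 2k+2$. If $L$ is generic, then $H_q(\I,L) = 0$ for all $q \le k$.
\end{prop}

Fix a primitive $x \in H$. Since $k \le g-2$, Proposition~\ref{prop:minahan} and the spectral sequence~\eqref{eq:ss} reduce the proposition to the following lemma.

\begin{lemma} \label{lemma:stab}
Under the same hypotheses, $H_q(\I_{\sigma},L) = 0$ for every simplex $\sigma$ of $X_x$ and all $q \le k$.
\end{lemma}

\begin{proof}
If two vertices of $\sigma$ define an essential bounding pair map, then this map is central in $\I_{\sigma}$, and the homology vanishes in all degrees. Otherwise, either $\sigma = \{a\}$, or $\sigma = \{a,a'\}$ and the curves $a$, $a'$ and $\partial\Sigma$ bound a pair of pants. In both cases, the surface $\Sigma'$ obtained by cutting along $\sigma$ has a component $S$ of genus $g-1$. Let $a^+$ and $a^-$ be the two boundary circles of $\Sigma'$ that come from $a$, labelled so that $a^+ \subset S$.

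Let $\Gamma$ be the preimage of $\I$ in the mapping class group of $\Sigma'$, taken relative to the boundary. Then $\Gamma$ surjects onto $\I_{\sigma}$, and the kernel $Z$ is a central free abelian group generated by differences of boundary twists~\cite[\S3.6]{FM}. In the Hochschild--Serre spectral sequence of this extension, we have
$$E^2_{p,q} = H_p(\I_{\sigma},L) \otimes \wedge^q Z.$$
So the first non-zero group $H_p(\I_{\sigma},L)$ survives to the abutment. It therefore suffices to show that $H_q(\Gamma,L) = 0$ for $q \le k$.

Let $\Gamma$ act on the complex $Y(S)$ of tori tethered to an interval in $a^+$. Since $(g-4)/2 \ge k-1$, this complex is $(k-1)$-connected by Proposition~\ref{prop:tether}. Let $\tau$ be a $p$-simplex with $p \le k$. A regular neighbourhood of the union of $a^+$ with the tori and tethers of $\tau$ has genus $p+1$ and two boundary circles. One of these is $a^+$; call the other $d$. Put
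$$\beta = T_d\, T_{a^-}^{-1}.$$
The image of $\beta$ in $\Mod$ is the bounding pair map $T_d T_a^{-1}$. It is essential, because $1 \le p+1 \le k+1 \le g-2$. Thus $\beta \in \Gamma$, and $\beta-1$ is bijective on $L$.

The curves $d$ and $a^-$ are disjoint from the tori and tethers of $\tau$, so $\beta$ fixes each vertex of $\tau$. The stabilizer $\Gamma_{\tau}$ preserves the isotopy classes of $d$ and $a^-$, so $\beta$ is central in $\Gamma_{\tau}$. Hence $H_*(\Gamma_{\tau},L_{\tau}) = 0$. We have shown that the spectral sequence~\eqref{eq:ss} for $Y(S)$ has $E^1_{p,q} = 0$ whenever $p \le k$, and the lemma follows.
\end{proof}

\section{Finite generation over \texorpdfstring{$\Z$}{Z}}

If $N$ were abelian, we could measure a finitely generated $\Lambda$-module by its support in a torus. For nilpotent $N$ we use the following substitute.

For non-zero $\chi \in V^* = \Hom(N,\R)$, the \emph{Novikov ring} $\Nov$ consists of the formal sums $\sum_{h \in N} n_h h$, with $n_h \in \Z$, that have only finitely many non-zero terms with $\chi(h) \le r$ for each real $r$. If $\chi(h) \ne 0$, then a geometric series shows that $h-1$ is a unit of $\Nov$.

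\begin{df}
For a finitely generated $\Lambda$-module $M$, let $\Delta(M)$ be the set of $\chi \in V^* \smallsetminus \{0\}$ such that $\Nov \otimes_{\Lambda} M \ne 0$.
\end{df}

We need four lemmas. The first two record standard properties of these objects.

\begin{lemma} \label{lemma:tor}
If a $\Lambda$-module $B$ is finitely generated over $\Z$, then $\Tor^{\Lambda}_p(\Nov,B) = 0$ for all $p \ge 0$ and all $\chi \ne 0$.
\end{lemma}

\begin{lemma} \label{lemma:sigma}
Let $M$ be a finitely generated $\Lambda$-module.
\begin{enumerate}
\item The set $\Delta(M)$ is closed in $V^* \smallsetminus \{0\}$ and is stable under positive scalars. If the action of $N$ on $M$ extends to $Q$, then $\Delta(M)$ is stable under $\Sp$.
\item If $\Delta(M)$ is empty, then $M$ is finitely generated over $\Z[\gamma_2 N]$.
\end{enumerate}
\end{lemma}

The third is the gap principle. It plays the part of the lower bound on dimension in~\cite{CE}. For $b \in \B$, let $b^{\perp} \subset V^*$ be the hyperplane of characters that vanish on $b$.

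\begin{lemma} \label{lemma:gap}
Let $\Delta$ be a closed subset of $V^* \smallsetminus \{0\}$ that is stable under positive scalars and under $\Sp$. If $\Delta \subset \bigcup_{b \in \B} b^{\perp}$, then $\Delta$ is empty.
\end{lemma}

The fourth handles all the deeper layers of $N$ at once. It is the reason that our range is independent of $s$.

\begin{lemma} \label{lemma:distort}
If a $\Lambda$-module is finitely generated over $\Z[\gamma_2 N]$, then it is finitely generated over $\Z$.
\end{lemma}

We first explain how the lemmas imply the main theorem.

\subsection{Proof of Theorem~\ref{theorem:main}}
We may assume that $s \ge 2$. We show by induction on $k$ that $M_k$ is finitely generated over $\Z$ when $g \ge 2k+2$. We have $M_0 = \Z$, so let $k \ge 1$ and assume the claim in lower degrees. By Proposition~\ref{prop:lambda}, the module $M_k$ is finitely generated over $\Lambda$.

Suppose that $\chi \in V^*$ satisfies $\chi(b) \ne 0$ for all $b \in \B$. Then $\Nov$, with $\I$ acting by right multiplication, is a generic module. So $H_k(\I,\Nov) = 0$ by Proposition~\ref{prop:vanish}. As $\Nov$ is torsion free over $\Z$, the Hochschild--Serre spectral sequence for $\gamma_s\I \subset \I$ reads
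$$E^2_{p,q} = \Tor^{\Lambda}_p(\Nov,M_q) \Longrightarrow H_{p+q}(\I,\Nov).$$
The rows $q<k$ vanish, by the inductive hypothesis and Lemma~\ref{lemma:tor}. Hence
$$\Nov \otimes_{\Lambda} M_k \simeq H_k(\I,\Nov) = 0.$$
This proves that $\Delta(M_k) \subset \bigcup_{b \in \B} b^{\perp}$. By Lemma~\ref{lemma:sigma}(1) and Lemma~\ref{lemma:gap}, the set $\Delta(M_k)$ is empty. By Lemma~\ref{lemma:sigma}(2) and Lemma~\ref{lemma:distort}, the module $M_k$ is finitely generated over $\Z$. This completes the induction.

Now let $\gamma_s\I \subset G \subset \I$, and consider the spectral sequence
\begin{equation} \label{eq:HS}
E^2_{p,q} = H_p(G/\gamma_s\I, M_q) \Longrightarrow H_{p+q}(G,\Z).
\end{equation}
The group $G/\gamma_s\I$ is polycyclic, and so of type $\FP_{\infty}$. Hence every term with $q \le k$ is finitely generated, and so is $H_k(G,\Z)$. \qed

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lemma:tor}]
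Put $N' = \gamma_2 N$ and $A = N/N'$. As a right $\Z[N']$-module, $\Nov$ is the directed union of the products $\prod_{\alpha \in D} \Z[\alpha]$. Here $\Z[\alpha]$ is the span of the coset $\alpha$, which is free of rank one, and $D$ runs over the subsets of $A$ that have finitely many elements with $\chi \le r$ for each $r$.

Since $\Z[N']$ is Noetherian, $B$ has a resolution by finitely generated free $\Z[N']$-modules. So $\Tor^{\Z[N']}_*(-,B)$ commutes with products, as well as with directed unions. It follows that $\Tor^{\Z[N']}_q(\Nov,B)$ vanishes for $q>0$, and that for $q=0$ it is
$$\widehat{B} = \bigcup_D \prod_{\alpha \in D} \Z[\alpha] \otimes_{\Z[N']} B.$$
The Hochschild--Serre spectral sequence now gives $\Tor^{\Lambda}_p(\Nov,B) \simeq H_p(A,\widehat{B})$.

An element $t \in A$ acts on $\widehat{B}$ by moving the factor indexed by $\alpha$ to the one indexed by $\alpha t^{-1}$. Choose $t$ with $\chi(t)<0$. Then $\sum_{n \ge 0} t^n$ is a well defined operator on $\widehat{B}$, inverse to $1-t$. Since $A$ is abelian, we conclude that $H_*(A,\widehat{B}) = 0$.
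\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:sigma}]
Let $e$ be a column vector whose entries $e_1,\ldots,e_n$ generate $M$. Say that a matrix over $\Lambda$ is \emph{$\chi$-positive} if $\chi>0$ on its support, that is, on every element of $N$ occurring in one of its entries. We claim that
\begin{equation} \label{eq:theta}
\chi \notin \Delta(M) \iff e = \Theta e \ \text{ for some $\chi$-positive matrix $\Theta$.}
\end{equation}
If $\Theta$ exists, then $1-\Theta$ is invertible over $\Nov$, and so $\Nov \otimes_{\Lambda} M = 0$. Conversely, let $D$ be a finite matrix whose rows generate the relations among the $e_i$. If $\Nov \otimes_{\Lambda} M = 0$, then $WD = 1$ for some matrix $W$ over $\Nov$. Discard the terms of $W$ on which $\chi$ exceeds a sufficiently large constant. This leaves a matrix $W_0$ over $\Lambda$ such that $\Theta = 1 - W_0 D$ is $\chi$-positive, and $\Theta e = e$. This proves the claim.

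For fixed $\Theta$, the characters $\chi$ for which $\Theta$ is $\chi$-positive form an open cone. If $u \in Q$, then $ue$ is another vector of generators, and $e = \Theta e$ implies $ue = (u\Theta u^{-1})\,ue$. Part~(1) follows.

For~(2), choose an inner product on $V$, and write $\bar h \in V$ for the image of $h \in N$. By~\eqref{eq:theta} and the compactness of the unit sphere, there are finitely many matrices $\Theta_i$ with $e = \Theta_i e$, and an $\varepsilon>0$, such that each unit vector $\chi \in V^*$ is at least $\varepsilon$ on the support of some $\Theta_i$. Let $C$ bound $|\bar u|^2$ for all $u$ in these supports.

Suppose that $|\bar h| > C/2\varepsilon$, and choose $\Theta_i$ for the unit vector $\chi = -\langle \bar h, \cdot\, \rangle/|\bar h|$. For $u$ in the support of $\Theta_i$, we have
$$|\bar h + \bar u|^2 \le |\bar h|^2 - 2\varepsilon|\bar h| + C < |\bar h|^2.$$
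So the identity $he = h\Theta_i e$ expresses each $he_j$ as an integral combination of elements $h'e_l$ with $|\bar h'| < |\bar h|$. The image of $N$ in $V$ is a lattice. By induction, $M$ is therefore spanned by the elements $he_j$ with $|\bar h| \le C/2\varepsilon$. These $h$ lie in finitely many cosets of $\gamma_2 N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:gap}]
Suppose that $\Delta$ is non-empty, and view it as a compact subset of the sphere of rays in $V^*$. By Zorn's lemma, it contains a minimal non-empty closed $\Sp$-stable subset $\Delta_0$. Since $\B$ is countable, Baire's theorem shows that some $b^{\perp}$ contains a non-empty relatively open subset of $\Delta_0$. The translates of this open set cover $\Delta_0$ by minimality, and finitely many of them suffice by compactness. Hence
$$\Delta_0 \subset b_1^{\perp} \cup \cdots \cup b_n^{\perp}$$
for some $b_i \in \B$.

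Finite unions of linear subspaces are the closed sets of a Noetherian topology on $V^*$. The closure of $\Delta_0$ in this topology has finitely many irreducible components. They are non-zero linear subspaces, and $\Sp$ permutes them. Let $W$ be one of them. It is stable under a subgroup of finite index in $\Sp$. Such a subgroup is Zariski dense in $\Sp_{2g}(\R)$, so $W$ is stable under all of $\Sp$.

Being irreducible, $W$ lies in one of the hyperplanes $b_i^{\perp}$. It then annihilates the whole $\Sp$-orbit of the class of $b_i$. By Lemma~\ref{lemma:span} we get $W = 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:distort}]
Write $N_j = \gamma_j N$, and let $M$ be a $\Lambda$-module that is generated over $\Z[N_j]$ by a finite set $E$, for some $j \ge 2$. Since $N$ is nilpotent, it suffices to show that $M$ is finitely generated over $\Z[N_{j+1}]$.

The abelian group $A = N_j/N_{j+1}$ is generated by finitely many commutators $[u_i,v_i]$ with $u_i \in N$ and $v_i \in N_{j-1}$. Fix a finite symmetric generating set $U$ of $N$ that contains all the $u_i$ and $v_i$. For $h \in N_j$, let $\|h\|$ be the word length of its image in $A$ with respect to the $[u_i,v_i]$. Let $M(r)$ be the span of the elements $he$ with $h \in N_j$, $\|h\| \le r$ and $e \in E$. Each $M(r)$ is a finitely generated $\Z[N_{j+1}]$-module, and their union is $M$.

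Choose $C$ with $UE \subset M(C)$. Conjugation by $N$ is trivial on $A$, so the identity $uhe = (uhu^{-1})\,ue$ gives
\begin{equation} \label{eq:move}
uM(r) \subset M(r+C) \qquad \text{for all } u \in U.
\end{equation}
On the other hand, the commutator map $N \times N_{j-1} \rightarrow A$ is multiplicative in each variable. Any integer $n \ge 0$ can be written as $m^2 + m'$ with $0 \le m' \le 2m$, and then
$$[u_i,v_i]^{\pm n} \equiv [u_i^{\pm m},v_i^{m}]\,[u_i,v_i]^{\pm m'} \pmod{N_{j+1}}.$$
So there is a constant $C'$ such that every $h \in N_j$ with $\|h\| \le r$ lies in $N_{j+1}w$ for some word $w$ in $U$ of length at most $C'\sqrt{r}$. Applying~\eqref{eq:move} once for each letter of $w$, we obtain
$$M(r) \subset M(CC'\sqrt{r}).$$
Thus $M(r) = M(r-1)$ for all large $r$, and $M$ is equal to some $M(r)$.
\end{proof}

\begin{remark}
Symmetry alone would not force $\Delta(M_k)$ to be empty. For example, when $\Sigma$ has boundary, the decomposable vectors form a proper closed $\Sp$-stable cone in $V^* \simeq \wedge^3 H_{\R}$. Lemma~\ref{lemma:gap} says that every non-empty cone of this kind contains a character to which Proposition~\ref{prop:vanish} applies.
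\end{remark}

\subsection{Consequences for finite covers}

\begin{proof}[Proof of Theorem~\ref{theorem:covers}]
For~(1), we may again assume that $s \ge 2$. Choose a subnormal series of $N$ with cyclic quotients, say of length $l$. Every subgroup of $N$ has such a series of the same length. Each homology group of a cyclic group with coefficients in a module $B$ is a subquotient of $B$. By $l$ applications of the Hochschild--Serre spectral sequence, the number of generators of $H_p(G/\gamma_s\I,M_q)$ is therefore bounded in terms of $p$, $l$ and the number of generators of the abelian group $M_q$. Now use~\eqref{eq:HS}.

For~(2), take $s=2$, so that $N$ is abelian and every character of $\I$ factors through $N$. There is a spectral sequence
$$E^2_{p,q} = H_p(N, M_q \otimes \C_{\rho}) \Longrightarrow H_{p+q}(\I,\C_{\rho}).$$
For $q \le k$, the space $M_q \otimes \C$ is finite dimensional. So the row $q$ vanishes unless $\rho^{-1}$ is one of the finitely many characters of $N$ that occur in $M_q \otimes \C$. This finite set is stable under $\Sp$. Each of its members is thus fixed by a subgroup $\Gamma \subset \Sp$ of finite index, and factors through the coinvariants $N_{\Gamma}$. The group $N_{\Gamma}$ is finite, because $\Gamma$ is Zariski dense and $V$ has no trivial constituent.
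\end{proof}

Part~(2) is a higher degree version of the finiteness of the first characteristic variety of $\I$, proved in~\cite{DP}.

\subsection{Relation to the unstable range}
We do not know whether the bound $g \ge 2k+2$ is optimal. It enters only in Lemma~\ref{lemma:stab}, through the connectivity of the complex of tethered tori; every other step works for $g \ge k+2$. For the Johnson kernel of a closed surface, Theorem~\ref{theorem:main} and Example~\ref{example:kernel} place the first degree with infinitely generated homology between $\lfloor g/2 \rfloor$ and $2g-3$. Our results concern homology only, and do not show that any of the groups $\J(s)$ is finitely presented.

\end{document}
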